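\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib,algorithm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{asu}{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathrm{R}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Eliminating Error from Randomized Query Algorithms at Optimal Quadratic Cost Using First-Discovery Weighting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A randomized query algorithm for a total Boolean function can be made error-free by repeating it until the bits it has read determine the answer. The cost of doing so is usually bounded by a union bound over the minimal sets of bits that can change the value of the function. However, existing analyses lose a logarithmic factor, and the best known relation between zero-error and bounded-error query complexity has been $\R_0(f)=O(\R(f)^2\log \R(f))$. We remove this factor and prove that $\R_0(f)\le 18\R(f)^2+4\R(f)$ for every total Boolean function, which is optimal up to the constant. The proof counts the minimal sets with a device that we call ``first-discovery weighting'', in which a bit contributes a weight only in the first run that reads it. We show that at any input there are at most $(3e^2\R(f)/k)^k$ minimal sensitive blocks of size $k$, and at most $e^{6\R(f)}$ in all. The results extend to sabotage complexity and to any fixed input alphabet. They also determine the worst-case cost of error reduction at every error level, up to a constant factor.
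\end{abstract}

\section{Introduction}\label{sec:intro}

Query complexity measures how many input bits an algorithm must read in order to compute a function \citep{BdW02}. It is one of the few models in which different uses of randomness can be compared unconditionally. A bounded-error algorithm may give the wrong answer with probability $1/3$, and the least number of queries it needs is denoted by $\R(f)$. A zero-error algorithm must always be right, and the least expected number of queries it needs is denoted by $\R_0(f)$. We define both in Section~\ref{subsec:model}.

For a total function, meaning one that is defined on every input, the two measures are polynomially related. \citet{Nis91} proved a cubic bound. The quadratic relation $\R_0(f)=O(\R(f)^2)$ was raised among the open problems of \citet{Aar08}. \citet{Mid05} proved $\R_0(f)=O(\R(f)^2\log n)$, where $n$ is the input length, and \citet{KT16} improved this to $O(\R(f)^2\log \R(f))$. \citet{BK18} obtained the same form of bound with $\R(f)$ replaced by the sabotage complexity $\RS(f)=O(\R(f))$. In the other direction, \citet{ABB17} showed that the exponent $2$ cannot be lowered. Recently \citet{AIK26} and \citet{BK26} showed that even certificate complexity, which is a lower bound on $\R_0(f)$, can reach this exponent. To our knowledge, the logarithm in the upper bound has remained.

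The logarithm arises as follows. An algorithm can stop without risk of error once it has read a bit from every minimal sensitive block, that is, from every minimal set of bits whose change would alter the value of $f$. Each run of a bounded-error algorithm meets a given block with constant probability, so the logarithm of the number of blocks bounds the number of runs needed. Every minimal block has $O(\R(f))$ elements, and counting all sets of that size leads to $O(\R(f)\log n)$ runs. One can restrict attention to the $O(\R(f)^2)$ bits that are read with probability $\Omega(1/\R(f))$, but this still leaves $O(\R(f)\log\R(f))$ runs.

Our main contribution is a proof that $O(\R(f))$ runs suffice, so that
\begin{equation}\label{eq:main}
\R_0(f)\le 18\R(f)^2+4\R(f)\qquad\text{for every } f:\{0,1\}^n\to\{0,1\}.
\end{equation}
This determines the largest possible gap between the two measures up to a constant factor. It follows from a bound on the number of minimal sensitive blocks of each size $k$, and that bound is itself sharp up to a factor $C^k$ for an absolute constant $C$.

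Our method applies to any randomized algorithm that, for every two inputs with different values, has a fixed chance of reading a position where they differ. The intuition is that the algorithm can be used to describe a block. If we flip a minimal block and run the algorithm on the resulting input, then each element of the block is read with constant probability. Logarithmically many runs may be needed to read all of the elements, and describing each run in full would bring back the logarithm. But an element that has been found once never has to be described again. We therefore attach a weight to each element only at the first run that reads it, and we let the weights decrease geometrically over the runs. Then (i) all the runs together cost only a constant multiple of what one run costs, and (ii) a typical element is found so early that it loses only a constant factor in weight. We call this ``first-discovery weighting''.

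We next give two examples. Section~\ref{sec:def} contains the definitions and assumptions. Section~\ref{sec:count} introduces the weights and states the counting theorem, and Section~\ref{sec:zero} uses it to bound zero-error complexity. Section~\ref{sec:sharp} shows that both results are sharp. Section~\ref{sec:app} gives two further applications, and Section~\ref{sec:disc} discusses what remains open. Proofs of the theorems are in the Supplementary Materials.

\subsection{Example: A Conjunction of Disjunctions}\label{subsec:andor}

Arrange $km$ bits in $k$ rows of length $m$, and let $f=1$ when every row contains a one. At the all-zero input, a minimal sensitive block consists of one position from each row. There are $m^k$ such blocks, while $\R(f)\le km$. When $k=m$, the sensitivity and the certificate complexity both equal $k$, and there are $2^{k\log_2 k}$ blocks. Thus a count based on either of these two measures must lose a logarithm in the exponent.

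\subsection{Example: A Tournament of Dense Rows}\label{subsec:tournament}

Arrange $n^2$ bits in $n$ rows of length $n$. Two rows play a match by scanning their columns in a fixed order that depends on the pair, and a row wins if it shows a one strictly earlier than its opponent. Let $g_n=1$ when some row has at least $n/2$ ones and wins all of its matches. For suitable scanning orders, $\R(g_n)=\Theta(n)$. At the all-zero input, the minimal sensitive blocks are the halves of single rows. There are $n\binom{n}{n/2}=2^{\Theta(n)}$ of them, although the matrix has $2^{\Theta(n\log n)}$ subsets of that size. Our counting theorem shows that the same saving is available for every total function.

\section{Definitions and Assumptions}\label{sec:def}

\subsection{Notation and the Query Model}\label{subsec:model}

Let $\Sigma$ be an alphabet with $q\ge2$ letters, and let $f$ be a nonconstant function of $x\in\Sigma^n$ with values in an arbitrary set. For Boolean functions, $q=2$. We write $[n]=\{1,\dots,n\}$ and $\Delta(x,y)=\{i:x_i\ne y_i\}$.

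A decision tree $T$ queries coordinates of its input one at a time, and each query may depend on the earlier answers. Let $Q_T(x)$ be the set of coordinates that $T$ queries on $x$. A randomized algorithm is a distribution over decision trees. We write $\R_\varepsilon(f)$ for the least $r$ such that some distribution over trees of depth at most $r$ computes $f$ with error at most $\varepsilon$ on every input, and we set $\R(f)=\R_{1/3}(f)$. We write $\overline{\R}_\varepsilon(f)$ for the analogous quantity in which the depth is replaced by the expected number of queries on the worst input. As is customary, the symbol $\R_0(f)$ is reserved for $\overline{\R}_0(f)$.

\subsection{Sensitive Blocks and Certificates}

A set $B\subseteq[n]$ is a \emph{sensitive block} at $x$ if $B=\Delta(x,y)$ for some $y$ with $f(y)\ne f(x)$. Let $\cB(x)$ be the family of sensitive blocks at $x$ that are minimal under inclusion, and let $N_k(x)$ be the number of its members of size $k$. The \emph{sensitivity} of $f$ is $s=\max_x N_1(x)$.

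A set $C\subseteq[n]$ is a \emph{certificate} for $x$ if every input that agrees with $x$ on $C$ has the value $f(x)$. Equivalently, $C$ meets every member of $\cB(x)$.

\subsection{Detection Property of a Randomized Algorithm}\label{subsec:detect}

Our results use the following two assumptions.

\begin{asu}[Totality]\label{asu:total}
The function $f$ is defined on all of $\Sigma^n$.
\end{asu}

\begin{asu}[Detection]\label{asu:detect}
There are a number $p\in(0,1)$ and a random decision tree $T$ of depth at most $r$ such that
\[
P\{Q_T(x)\cap\Delta(x,y)\ne\emptyset\}\ge p\qquad\text{whenever } f(x)\ne f(y).
\]
\end{asu}

Throughout the paper we write $\rho=r/p$.

Any algorithm with error $\varepsilon\in(0,1/2)$ satisfies Assumption~\ref{asu:detect} with $p=1-2\varepsilon$. Indeed, a tree that misses $\Delta(x,y)$ on $x$ gives the same answer on $x$ and on $y$. It is therefore wrong on one of them, which happens with probability at most $2\varepsilon$. In particular, we may take $r=\R(f)$ and $\rho=3\R(f)$.

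For a Boolean function, the sabotage complexity $\RS(f)$ of \citet{BK18} is the least worst-case expected number of queries needed to locate a $*$ in a string over $\{0,1,*\}$ that can be completed both to a $0$-input and to a $1$-input. Run such an algorithm on $x$ and stop it after $\lfloor2\RS(f)\rfloor$ queries. Until it queries a coordinate in $\Delta(x,y)$, it behaves as it would if those coordinates were replaced by $*$. By Markov's inequality, Assumption~\ref{asu:detect} holds with $p=1/2$, $r=2\RS(f)$ and $\rho=4\RS(f)$.

\section{Counting Minimal Blocks Using First-Discovery Weights}\label{sec:count}

Fix an input $x$. For each $B\in\cB(x)$, choose an input $y^B$ with $\Delta(x,y^B)=B$ and $f(y^B)\ne f(x)$. Let $T_1,T_2,\dots$ be independent copies of $T$. The \emph{discovery time} of coordinate $i$ on an input $y$ is
\[
\tau_i(y)=\min\{j\ge1: i\in Q_{T_j}(y)\}.
\]
For a parameter $\lambda>0$, the \emph{first-discovery weight} of $B$ is
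\begin{equation}\label{eq:weight}
W_B=\prod_{i\in B}\mu_{\tau_i(y^B)},\qquad\text{where}\quad \mu_j=\lambda(1-p)^{j-1/p}.
\end{equation}
The factor $(1-p)^j$ makes the sequence $\mu_j$ summable, and this will bound $\sum_B W_B$ for every realization of the trees. The factor $(1-p)^{-1/p}$ compensates for the mean discovery time, which is at most $1/p$, and this will give $E(W_B)\ge\lambda^{|B|}$. Together the two facts yield the following theorem, which we prove in Supplementary Material~\ref{app:count}.

\begin{thm}\label{thm:count}
Suppose that Assumptions~\ref{asu:total} and~\ref{asu:detect} hold. For every input $x$ and every $\lambda>0$,
\begin{equation}\label{eq:gen}
1+\sum_{B\in\cB(x)}\lambda^{|B|}\le\exp\{e(q-1)\rho\lambda\}.
\end{equation}
Consequently, for every $k\ge1$,
\begin{equation}\label{eq:level}
N_k(x)\le\left\{\frac{e^2(q-1)\rho}{k}\right\}^k,
\end{equation}
and
\begin{equation}\label{eq:all}
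\ln|\cB(x)|\le s\ln\frac{e^2(q-1)\rho}{s}\le\{2+\ln(q-1)\}\rho.
\end{equation}
\end{thm}

For a Boolean function, these bounds read $N_k(x)\le(3e^2\R(f)/k)^k$ and $|\cB(x)|\le e^{6\R(f)}$.

To see why only the first discovery should be weighted, consider the weight $W'_B$ that has a factor $\mu_j$ for every element of $B$ read in run $j$. Table~\ref{tab:weights} compares the two weights over three runs. Each further run reads a constant fraction of $B$ on average, so $W'_B$ keeps acquiring factors, and these factors become smaller and smaller. In contrast, $W_B$ has exactly $|B|$ factors, and most of them come from the first few runs.

\begin{table}[htbp]
\centering
\caption{The first-discovery weight $W_B$ and the weight $W_B'$ that includes every reading, for $B=\{a,b,c\}$ and three runs. Each run column lists the elements of $B$ read in that run.}
\label{tab:weights}
\medskip
\begin{tabular}{lccccc}
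\toprule
 & Run 1 & Run 2 & Run 3 & $W_B$ & $W_B'$\\
\midrule
Example 1 & $a,b,c$ & $a,b,c$ & $a,b,c$ & $\mu_1^3$ & $\mu_1^3\mu_2^3\mu_3^3$\\
Example 2 & $a,b$ & $b,c$ & $a$ & $\mu_1^2\mu_2$ & $\mu_1^2\mu_2^2\mu_3$\\
Example 3 & none & $a$ & $a,b,c$ & $\mu_2\mu_3^2$ & $\mu_2\mu_3^3$\\
\bottomrule
\end{tabular}
\end{table}

Several ingredients of the proof have appeared in other settings. The observation that every element of a minimal block becomes sensitive when the block is flipped is due to \citet{Nis91}. Our bound for a single tree is a weighted form of Kraft's inequality, which also appears in the shrinkage lemma of \citet{Kot26}. Encoding a set in successive pieces of geometrically decreasing size is familiar from work on sunflowers and thresholds \citep{ALWZ21,Rao20,PP24}. There the pieces are revealed by random subsets of the ground set. Here they are revealed by adaptive runs of the algorithm on the flipped input.

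\begin{rmk}
\textit{(Dependence within a run.)} The elements of a block may be read in a highly dependent way. For example, a run may read either all of them or none of them. The proof uses only the mean of each discovery time, so it needs no assumption on this dependence.
\end{rmk}

\begin{rmk}
\textit{(Necessity of totality.)} Consider the partial function that distinguishes the all-zero string from the strings with exactly $n/2$ ones. One random query satisfies Assumption~\ref{asu:detect} with $p=1/2$. Yet the all-zero string has $\binom{n}{n/2}$ minimal sensitive blocks.
\end{rmk}

\section{Eliminating Error at Quadratic Cost}\label{sec:zero}

Algorithm~\ref{alg:repeat} is the repetition scheme behind the earlier upper bounds \citep{Mid05,KT16,BK18}. It does not compute the weights \eqref{eq:weight}, which are used only in the analysis. Theorem~\ref{thm:zero} bounds its cost and is proved in Supplementary Material~\ref{app:zero}.

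\begin{algorithm}[htbp]
\caption{Repetition until a certificate is found}\label{alg:repeat}
\textbf{Step 1}: Set $C=\emptyset$.\\
\textbf{Step 2}: Draw a new independent copy of $T$, run it on $x$, and add $Q_T(x)$ to $C$.\\
\textbf{Step 3}: If all inputs that agree with $x$ on $C$ have the same value of $f$, output that value. Otherwise return to Step 2.
\end{algorithm}

\begin{thm}\label{thm:zero}
Suppose that Assumptions~\ref{asu:total} and~\ref{asu:detect} hold. Algorithm~\ref{alg:repeat} never errs, and on every input its expected number of queries is at most
\begin{equation}\label{eq:cost}
\rho s\ln\frac{e^2(q-1)\rho}{s}+\rho+r\ \le\ \{2+\ln(q-1)\}\rho^2+\rho+r.
\end{equation}
In particular, every total Boolean function satisfies
\[
\R_0(f)\le18\R(f)^2+4\R(f)\qquad\text{and}\qquad \R_0(f)\le32\RS(f)^2+6\RS(f).
\]
\end{thm}

\begin{rmk}
\textit{(Small sensitivity and small advantage.)} For Boolean functions, the left side of \eqref{eq:cost} gives $\R_0(f)=O\big(\R(f)\,s\log(2+\R(f)/s)\big)$. Taking $p=1-2\varepsilon$ on the right side gives $\R_0(f)\le4\R_\varepsilon(f)^2/(1-2\varepsilon)^2$ for every $\varepsilon\in(0,1/2)$. Amplifying the algorithm by a majority vote before applying \eqref{eq:main} would give the fourth power of $1/(1-2\varepsilon)$ instead.
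\end{rmk}

\begin{rmk}\label{rmk:tail}
\textit{(Tail of the cost.)} When $q=2$, for every $u\ge0$ the probability that Algorithm~\ref{alg:repeat} makes more than $2\rho^2+u\rho+r$ queries is at most $e^{-u}$. This is also shown in Supplementary Material~\ref{app:zero}.
\end{rmk}

\section{Sharpness}\label{sec:sharp}

\subsection{The Number of Blocks}

For the function in Section~\ref{subsec:andor} we may take $\rho=3km$. The bound \eqref{eq:level} then gives $N_k(0)\le(3e^2m)^k$, and the true value is $m^k$. Thus, for all $k$ and $m$, only the constant inside the braces in \eqref{eq:level} can be improved.

\subsection{The Cost of Reducing Error}

Quadratic separations between $\R_0$ and $\R$ are already known \citep{ABB17,AIK26,BK26}, and we do not claim the separation below as new. We include a proof in Supplementary Material~\ref{app:sharp} so that the comparison, which must be free of logarithmic factors, is self-contained at every error level. The function is the one in Section~\ref{subsec:tournament}. It is in the style of the unambiguous formulas of \citet{Pab26} and \citet{AIK26}.

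\begin{thm}\label{thm:sharp}
For every positive multiple $n$ of $4$, there is a total Boolean function $g_n$ on $n^2$ bits such that $\R(g_n)\le4000n$ and, for all $\varepsilon\in[0,1/8]$,
\[
\overline{\R}_\varepsilon(g_n)\ge\min\left\{\frac{n^2}{8},\ \frac n4\log_2\frac1{4\varepsilon}\right\}.
\]
For $\varepsilon=0$ the right side is $n^2/8$.
\end{thm}

\begin{cor}\label{cor:all}
For $m\ge16000$ and $\varepsilon\in[0,1/8]$, the supremum of $\overline{\R}_\varepsilon(f)$ over total Boolean functions with $\R(f)\le m$ is
\[
\Theta\big(m\cdot\min\{\log(1/\varepsilon),\,m\}\big),
\]
with absolute implied constants.
\end{cor}

The upper bound $O(m\log(1/\varepsilon))$ follows from a majority vote, and the upper bound $O(m^2)$ is Theorem~\ref{thm:zero}. For the lower bound, apply Theorem~\ref{thm:sharp} with $n=4\lfloor m/16000\rfloor$, and note that $\log_2(1/(4\varepsilon))\ge\frac13\log_2(1/\varepsilon)$ when $\varepsilon\le1/8$.

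\section{Application}\label{sec:app}

\subsection{Normal Forms of Monotone Functions}

Let $f$ be a nonconstant monotone Boolean function. Its minterms are the members of $\cB(0^n)$, and its maxterms are the members of $\cB(1^n)$. By \eqref{eq:all}, $f$ has a disjunctive normal form with at most $e^{6\R(f)}$ terms and a conjunctive normal form with at most $e^{6\R(f)}$ clauses. Read in the other direction, \eqref{eq:level} is a lower bound on query complexity: a function with $N$ minterms of size $k$ has $\R(f)\ge kN^{1/k}/(3e^2)$.

\subsection{Adversarial Changes at Random Positions}

Let $f$ be a total Boolean function, and suppose that every sensitive block at $x$ has at least $k$ elements. Mark each coordinate independently with probability $\eta$, and let an adversary who sees the marks change any of the marked bits. The adversary can alter the value of $f$ only if some member of $\cB(x)$ is entirely marked. Put $\lambda=k/(3e\R(f))$. If $\eta\le\lambda$, then by \eqref{eq:gen} this event has probability at most
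\[
\sum_{B\in\cB(x)}\eta^{|B|}\le\Big(\frac\eta\lambda\Big)^k\sum_{B\in\cB(x)}\lambda^{|B|}\le\left\{\frac{3e^2\eta\R(f)}{k}\right\}^k.
\]
Thus an input that withstands any $k-1$ changes also withstands, except with probability $2^{-k}$, arbitrary changes on a random set of density $k/(6e^2\R(f))$.

\section{Discussion}\label{sec:disc}

We proved that the zero-error query complexity of a total Boolean function is at most a constant times the square of its bounded-error query complexity. This matches the known separations. The zero-error algorithm is plain repetition, and the improvement comes from a count of minimal sensitive blocks in which each coordinate is weighted only when it is first read.

The result concerns expected cost, and it does not give a quadratic bound on the deterministic query complexity $\mathrm D(f)$. The best bound that we know of for that measure is $\mathrm D(f)=O(\R(f)^{2.943})$, due to \citet{Kot26}, and we do not improve it. Our union bound is over the blocks at a single input, whereas a deterministic algorithm must succeed on all inputs at once.

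Two smaller questions also remain. The bound \eqref{eq:cost} grows like $\log q$ with the size of the alphabet, and we do not know whether $\R_0(f)=O(\R(f)^2)$ holds with a constant that is independent of $q$. We also do not know whether $\R_0(f)=O(\R(f)\,s)$. The example in Section~\ref{subsec:andor} shows that the latter cannot follow from a better count of blocks alone.

\newpage
\appendix
\numberwithin{equation}{section}
\section*{Supplementary Materials}

\section{Proof of Theorem~\ref{thm:count}}\label{app:count}

We first prove three lemmas. The first is the observation of \citet{Nis91}, and it is the only place where totality is used.

\begin{lem}\label{lem:minimal}
Suppose that Assumptions~\ref{asu:total} and~\ref{asu:detect} hold. For every $B\in\cB(x)$ and $i\in B$, we have $P\{i\in Q_T(y^B)\}\ge p$. Moreover, $1\le|B|\le s\le\rho$.
\end{lem}

\begin{proof}
Let $z$ be obtained from $y^B$ by resetting coordinate $i$ to $x_i$. By Assumption~\ref{asu:total}, $f(z)$ is defined. The set $\Delta(x,z)=B\setminus\{i\}$ is a proper subset of $B$, so minimality gives $f(z)=f(x)\ne f(y^B)$. Hence $\{i\}$ is a sensitive block at $y^B$, and Assumption~\ref{asu:detect} applied to the pair $(y^B,z)$ gives the first claim.

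Since this holds for every $i\in B$, we have $|B|\le N_1(y^B)\le s$. The block $B$ is nonempty because $f(y^B)\ne f(x)$. Finally, at an input with $s$ sensitive coordinates, each of them is queried with probability at least $p$, and at most $r$ coordinates are queried. Therefore $sp\le r$.
\end{proof}

For a leaf $\ell$ of a decision tree and a string $z\in\Sigma^n$, let $d(\ell,z)$ be the number of queries on the path to $\ell$ whose answers disagree with $z$. We assume without loss of generality that no coordinate is queried twice on a path.

\begin{lem}\label{lem:kraft}
For every deterministic tree of depth at most $r$, every $z\in\Sigma^n$ and every $\mu>0$,
\[
\sum_\ell\mu^{d(\ell,z)}\le\{1+(q-1)\mu\}^r,
\]
where the sum is over the leaves of the tree.
\end{lem}

\begin{proof}
We use induction on the depth. A tree consisting of a single leaf has sum $1$. Otherwise, one branch at the root agrees with $z$ and contributes the factor $1$, and the other $q-1$ branches each contribute the factor $\mu$. By the induction hypothesis, the sum in each subtree is at most $\{1+(q-1)\mu\}^{r-1}$.
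\end{proof}

\begin{lem}\label{lem:many}
Fix $x$, deterministic trees $T_1,\dots,T_t$ of depth at most $r$, and positive numbers $\mu_1,\dots,\mu_t$. Let $Y_t$ be the set of inputs $y$ with $\Delta(x,y)\subseteq\bigcup_{j\le t}Q_{T_j}(y)$. Then
\[
\sum_{y\in Y_t}\ \prod_{i\in\Delta(x,y)}\mu_{\tau_i(y)}\le\prod_{j=1}^t\{1+(q-1)\mu_j\}^r.
\]
\end{lem}

\begin{proof}
Consider any tuple $(\ell_1,\dots,\ell_t)$ in which $\ell_j$ is a leaf of $T_j$. Put $z^0=x$, and let $z^j$ be obtained from $z^{j-1}$ by overwriting the coordinates queried on the path to $\ell_j$ with the answers on that path. Give the tuple the weight
\[
w(\ell_1,\dots,\ell_t)=\prod_{j=1}^t\mu_j^{d(\ell_j,z^{j-1})}.
\]
The string $z^{j-1}$ depends only on $\ell_1,\dots,\ell_{j-1}$. We may therefore sum over $\ell_t$, then over $\ell_{t-1}$, and so on, applying Lemma~\ref{lem:kraft} each time. This gives
\begin{equation}\label{eq:tuples}
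\sum_{\ell_1,\dots,\ell_t}w(\ell_1,\dots,\ell_t)\le\prod_{j=1}^t\{1+(q-1)\mu_j\}^r.
\end{equation}

Now let $y\in Y_t$, and let $\ell_j$ be the leaf of $T_j$ that $y$ reaches. By induction on $j$, the string $z^j$ agrees with $y$ on $Q_{T_1}(y)\cup\dots\cup Q_{T_j}(y)$ and with $x$ elsewhere. A coordinate $i$ queried by $T_j$ thus disagrees with $z^{j-1}$ exactly when $i\in\Delta(x,y)$ and $\tau_i(y)=j$. It follows that
\[
w(\ell_1,\dots,\ell_t)=\prod_{i\in\Delta(x,y)}\mu_{\tau_i(y)}.
\]
Moreover, $z^t=y$ by the definition of $Y_t$, so different members of $Y_t$ give different tuples. The lemma now follows from \eqref{eq:tuples}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Write $a=e(q-1)\rho$, and let $\mu_j$ and $W_B$ be as in \eqref{eq:weight}.

\textbf{Step 1:} We bound the total weight from above. By Lemma~\ref{lem:minimal}, for $i\in B$ the time $\tau_i(y^B)$ is geometric with success probability at least $p$. It is therefore finite almost surely, and its mean is at most $1/p$. There are finitely many blocks, so almost surely there is a $t$ for which $Y_t$ contains every $y^B$. These inputs are distinct from one another and from $x$. The set $Y_t$ also contains $x$, whose term in Lemma~\ref{lem:many} is $1$. Hence, almost surely,
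\[
1+\sum_{B\in\cB(x)}W_B\le\prod_{j=1}^t\{1+(q-1)\mu_j\}^r\le\exp\Big\{(q-1)r\sum_{j=1}^\infty\mu_j\Big\}.
\]
The sum in the exponent is
\[
\sum_{j=1}^\infty\mu_j=\frac\lambda p(1-p)^{1-1/p}=\frac\lambda p\Big(1+\frac p{1-p}\Big)^{(1-p)/p}\le\frac{e\lambda}p.
\]
Thus
\begin{equation}\label{eq:upper}
1+\sum_{B\in\cB(x)}W_B\le e^{a\lambda}\qquad\text{almost surely}.
\end{equation}

\textbf{Step 2:} We bound each expected weight from below. We have
\[
E(\ln W_B)=|B|\ln\lambda+\ln(1-p)\sum_{i\in B}\big[E\{\tau_i(y^B)\}-1/p\big]\ge|B|\ln\lambda,
\]
because $\ln(1-p)$ is negative and every term of the sum is nonpositive. Jensen's inequality gives $E(W_B)\ge\lambda^{|B|}$. Taking expectations in \eqref{eq:upper} proves \eqref{eq:gen}.

\textbf{Step 3:} We choose $\lambda$. Taking $\lambda=k/a$ in \eqref{eq:gen} gives $N_k(x)\le(ea/k)^k$, which is \eqref{eq:level}. Next take $\lambda=s/a$. By Lemma~\ref{lem:minimal}, we have $\lambda\le1$ and $|B|\le s$ for every $B\in\cB(x)$. Therefore $|\cB(x)|\lambda^s\le e^s$, which is the first inequality in \eqref{eq:all}. The function $u\mapsto u\ln(ea/u)$ is increasing on $(0,a]$, and $s\le\rho\le a$. This gives the second inequality.
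\end{proof}

\section{Proof of Theorem~\ref{thm:zero}}\label{app:zero}

The algorithm gives an output only when $C$ is a certificate, so the output is always correct. Fix $x$, and let $M$ be the number of runs. Put $N=|\cB(x)|$, which is at least $1$ because $f$ is nonconstant.

If $M>t$, then some $B\in\cB(x)$ is missed by all of the first $t$ runs. By Assumption~\ref{asu:detect} applied to the pair $(x,y^B)$, each run misses a given $B$ with probability at most $1-p$. The runs are independent, so
\begin{equation}\label{eq:tail}
P(M>t)\le N(1-p)^t\le Ne^{-pt}.
\end{equation}
Let $t_0=\lceil(\ln N)/p\rceil$, so that $N(1-p)^{t_0}\le1$. Then
\[
E(M)=\sum_{t\ge0}P(M>t)\le t_0+\sum_{j\ge0}(1-p)^j\le\frac{\ln N}p+1+\frac1p.
\]
Each run makes at most $r$ queries, so the expected number of queries is at most $\rho\ln N+r+\rho$. Substituting \eqref{eq:all} gives \eqref{eq:cost}.

For a Boolean function, set $q=2$ and use Section~\ref{subsec:detect}. The choice $(r,\rho)=(\R(f),3\R(f))$ gives $18\R(f)^2+4\R(f)$. The choice $(r,\rho)=(2\RS(f),4\RS(f))$ gives $32\RS(f)^2+6\RS(f)$. Both bounds hold trivially for constant functions.

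For Remark~\ref{rmk:tail}, take $t=\lceil(2\rho+u)/p\rceil$ in \eqref{eq:tail}. Since $\ln N\le2\rho$, we get $P(M>t)\le e^{-u}$, and $t$ runs make at most $2\rho^2+u\rho+r$ queries. \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{app:sharp}

\subsection{Construction of the Function}

For each unordered pair of distinct rows $j,l\in[n]$, we use an infinite sequence of columns $\sigma_{jl}(1),\sigma_{jl}(2),\dots$ in which every column occurs. For nonempty $S\subseteq[n]$, let $t_{jl}(S)=\min\{t:\sigma_{jl}(t)\in S\}$.

\begin{lem}\label{lem:orders}
The sequences can be chosen so that $\sum_{l\ne j}t_{jl}(S)\le16n$ for every row $j$ and every $S$ with $|S|\ge n/4$.
\end{lem}

\begin{proof}
Choose all entries independently and uniformly. Almost surely, every column occurs in every sequence. For fixed $j$ and $S$, the variables $t_{jl}(S)$ are independent and geometric with success probability at least $1/4$. Each of them satisfies
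\[
E\{(8/7)^{t_{jl}(S)}\}\le\frac{(1/4)(8/7)}{1-(3/4)(8/7)}=2.
\]
By Markov's inequality, their sum exceeds $16n$ with probability at most $2^n(7/8)^{16n}$. There are at most $n2^n\le4^n$ pairs $(j,S)$, and $8(7/8)^{16}<0.95$. A union bound finishes the proof.
\end{proof}

Fix such sequences. Let $X$ be an $n\times n$ Boolean matrix with rows $X_1,\dots,X_n$. Row $j$ \emph{beats} row $l$ if, for some $t$, we have $X_j(\sigma_{jl}(t))=1$ and $X_l(\sigma_{jl}(u))=0$ for all $u\le t$. Two rows cannot beat each other. A \emph{champion} is a row that has at least $n/2$ ones and beats every other row. Let $g_n(X)=1$ if $X$ has a champion, and $g_n(X)=0$ otherwise.

\subsection{Upper Bound on the Bounded-Error Cost}

The algorithm keeps a row $h$, called the holder, and an integer counter. Row $1$ is the first holder, and the counter is set to $6$ whenever a row becomes the holder. In each of $3n$ rounds, the algorithm draws a uniformly random row $l$. If $l\ne h$, it plays a match, whose $t$-th step is as follows.
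\begin{enumerate}
\item[(a)] Query a uniformly random entry of row $h$. Add $2$ to the counter if the entry is $1$, and subtract $1$ otherwise. If the counter reaches $0$, then $l$ becomes the holder and the match ends.
\item[(b)] Query rows $h$ and $l$ in column $\sigma_{hl}(t)$. If row $l$ has a one there, then $l$ becomes the holder and the match ends. If only row $h$ has a one there, then the match ends with no change of holder.
\end{enumerate}
After the last round, the algorithm reads the whole row of the holder and rejects if it has fewer than $n/2$ ones. Otherwise it checks whether the holder is a champion, which takes at most $16n$ further queries by Lemma~\ref{lem:orders}. It accepts only if this check succeeds.

\textbf{Step 1:} We bound the error. The algorithm never accepts a $0$-input. Suppose that $c$ is a champion. With probability at least $1-e^{-3}$, row $c$ is drawn in some round. It is then the holder at the end of that round, because a holder survives a match only by beating the challenger.

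Consider the first time that $c$ is the holder. Since $c$ beats every other row, it can later be replaced only in (a). At least half of its entries are ones, and
\[
\tfrac12(2/3)^2+\tfrac12(2/3)^{-1}=35/36<1.
\]
Hence $(2/3)^{\text{counter}}$ is a supermartingale while $c$ is the holder, and the counter reaches $0$ with probability at most $(2/3)^6$. The algorithm therefore accepts with probability at least $1-e^{-3}-(2/3)^6>0.86$.

\textbf{Step 2:} We bound the cost on an arbitrary input. While the holder has fewer than $n/4$ ones, the counter has drift at most $-1/4$ per step. It starts at $6$ and stays nonnegative, so by optional stopping such a holder lasts at most $24$ steps in expectation. A holder is installed at most $3n+1$ times.

If instead a round starts with a holder $h$ whose set $S$ of ones has at least $n/4$ elements, then its match lasts at most $t_{hl}(S)$ steps. By Lemma~\ref{lem:orders}, the round takes at most $16$ steps on average over $l$.

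Each step makes at most $3$ queries. The expected number of queries is thus at most
\[
3\{24(3n+1)+16\cdot3n\}+17n=377n+72\le400n.
\]
We stop the algorithm and reject if it would exceed $4000n$ queries. By Markov's inequality this lowers the acceptance probability by at most $0.1$, so $\R(g_n)\le4000n$.

\subsection{Lower Bound at Small Error}

Consider an algorithm with error at most $\varepsilon$, and let $m$ be its expected number of queries on the all-zero matrix. Suppose that $m\le n^2/8$. Independently of the algorithm, choose a uniformly random row $j$ and a uniformly random set $S$ of $n/2$ positions in that row. The matrix whose ones are exactly $S$ has row $j$ as a champion, and the all-zero matrix has no champion. As in Section~\ref{subsec:detect}, the run on the all-zero matrix therefore misses $S$ with probability at most $2\varepsilon$.

Let $A$ be the number of positions that this run queries in row $j$. Since $E(A)\le m/n$, with probability at least $1/2$ we have $A\le2m/n\le n/4$. Given such a run and such a row, the set $S$ avoids the queried positions with probability
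\[
\prod_{i=0}^{A-1}\frac{n/2-i}{n-i}\ge4^{-A}\ge2^{-4m/n}.
\]
Hence $2\varepsilon\ge\frac12\,2^{-4m/n}$. This is impossible when $\varepsilon=0$, and otherwise it gives $m\ge(n/4)\log_2(1/(4\varepsilon))$. \qed

\end{document}
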